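\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title[Low-Dimensional Actions on Spheres]{Arithmetic Groups with a Low-Dimensional Action on a Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
We prove the topological version of Zimmer's conjecture, with the optimal bound, for actions on spheres and Euclidean spaces of the lattices $\SL_n(\OO)$, where $n\geqslant 6$ and $\OO$ is an order in an imaginary quadratic field or in an indefinite rational quaternion algebra. More generally, let $R$ be a ring whose rational span is a division ring $D$. If the elementary group $E_n(R)$, $n\geqslant 6$, acts non-trivially by homeomorphisms on a mod $2$ homology sphere of dimension less than $2n-1$, or on a mod $2$ acyclic manifold of dimension less than $2n$, then $D$ can be ordered.
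\end{abstract}

\section{Introduction}

A lattice in a semisimple Lie group is a discrete subgroup of finite covolume. Basic examples are the groups $\SL_n(\OO)$, where $\OO$ is an order in a finite-dimensional division algebra $D$ over $\QQ$. For $D=\QQ$ one gets a lattice in $\SL_n(\RR)$. An imaginary quadratic field gives a lattice in $\SL_n(\CC)$, and an indefinite quaternion algebra over $\QQ$ gives one in $\SL_{2n}(\RR)$.

Zimmer's conjecture predicts that a lattice of higher rank has only finite actions on manifolds whose dimension is too small for the ambient Lie group; see \cite{fisher}. For $C^2$ actions on closed manifolds it was proved by Brown, Fisher and Hurtado \cite{bfh} for lattices in $\SL_m(\RR)$, and by An, Brown and Zhang \cite{abz} for lattices in $\SL_n(\CC)$. Brown, Rodriguez Hertz and Wang \cite{brhw} classified the smooth actions in the critical dimensions. All these proofs depend on derivatives.

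Much less is known about actions by homeomorphisms. The case of the circle is due to Witte \cite{witte} and to Deroin and Hurtado \cite{dh}. For spheres of higher dimension, Parwani \cite{parwani}, Zimmermann \cite{zimmermann}, and Bridson and Vogtmann \cite{bv} applied Smith theory to the finite subgroups of $\SL_n(\ZZ)$, and Ye \cite{ye} extended the outcome to the group $E_n(R)$ generated by the elementary matrices over a ring $R$.

\begin{fact}[\cite{bv,ye}]\label{old}
Let $n\geqslant 3$. Every action of $E_n(R)$ on a mod $2$ homology sphere of dimension less than $n-1$, or on a mod $2$ acyclic manifold of dimension less than $n$, is trivial.
\end{fact}

The topological version of Zimmer's conjecture, for which we refer to \cite{weinberger,yesurvey}, includes the following question.

\medskip
Let $\Gamma$ be a lattice in $\SL_m(\RR)$ or in $\SL_n(\CC)$, where $m,n\geqslant 3$. Must every action of $\Gamma$ by homeomorphisms on a closed manifold of dimension less than $m-1$, respectively $2n-2$, have finite image?
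\medskip

Fact~\ref{old} settles this for $\SL_n(\ZZ)$ acting on spheres. For the imaginary quadratic and quaternionic lattices above it reaches only half of the predicted range. Units of order $3$ or $4$ in $\OO$ supply more diagonal torsion, but a general order has no such units, and we know of no earlier improvement of Fact~\ref{old} valid for all these lattices.

We cover the whole range on spheres when $n\geqslant 6$. Our method needs the torsion of $\SL_n(\ZZ)$ and the homological hypothesis on the manifold, so it leaves the question open for torsion-free lattices and for general manifolds. The main result is as follows.

\begin{theorem}\label{main}
Let $n\geqslant 6$, let $D$ be a division ring of characteristic $0$, and let $R$ be a subring with $\QQ R=D$. Let $X$ be a mod $2$ homology sphere of dimension less than $2n-1$, or a mod $2$ acyclic manifold of dimension less than $2n$. If $E_n(R)$ acts non-trivially on $X$ by homeomorphisms, then $D$ can be ordered.
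\end{theorem}

For rings of algebraic integers this takes a simple form.

\begin{corollary}\label{integers}
Let $n\geqslant 6$ and let $\OO$ be the ring of integers of a totally imaginary number field. Then every action of\/ $\SL_n(\OO)$ by homeomorphisms on $S^d$ with $d<2n-1$, or on $\RR^d$ with $d<2n$, is trivial.
\end{corollary}

The linear action on $\CC^n$ shows that neither bound can be raised. In Section~\ref{sec:lattices} we obtain the following statement about lattices.

\begin{theorem}\label{lattices}
Let $n\geqslant 6$, let $\OO$ be an order in a finite-dimensional division algebra $D$ over $\QQ$, and let\/ $\Gamma$ be a subgroup of finite index in $\SL_n(\OO)$ which contains $\SL_n(\ZZ)$. Assume that $D$ does not embed in $\RR$. Then every action of\/ $\Gamma$ by homeomorphisms on a mod $2$ homology sphere of dimension less than $2n-1$, or on a mod $2$ acyclic manifold of dimension less than $2n$, has finite image. Both bounds are optimal whenever $D$ embeds in $M_2(\RR)$.
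\end{theorem}

The strategy comes from the work of Berkman and Borovik \cite{bb} on groups of finite Morley rank. There, a large elementary abelian $2$-group splits a module into weight spaces of rank one, these give pseudoreflections, and the pseudoreflections reveal the field over which the group is defined. Here the diagonal matrices with entries $\pm1$ are still forced to have weights of multiplicity one, as long as there is no room for two copies of the natural module (Section~\ref{sec:special}). They therefore act as topological reflections on a suitable fixed point set (Section~\ref{sec:prelim}). The two sides of a reflection define an order on the additive group of $R$ (Section~\ref{sec:add}), and a connectedness argument shows that this order respects multiplication (Section~\ref{sec:ident}). Reading an order of the coordinates from the sides of hyperplanes is a classical idea in the foundations of geometry; see Sperner \cite{sperner}.

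\section{Background Material}

All actions are by homeomorphisms, all homology has coefficients in $\ZZ/2$, and manifolds are second countable and have no boundary. A \emph{homology sphere} is a closed manifold with the homology of the sphere of the same dimension. We write $Z^A$ for the fixed point set of $A$ in $Z$.

Rings are associative and have an identity. An \emph{ordering} of a division ring $D$ is a subset $P$, closed under addition and multiplication, such that $D=P\sqcup\{0\}\sqcup(-P)$.

Let $[n]=\{1,\dots,n\}$. For $J\subseteq[n]$, let $E_J(R)$ be the group generated by the elementary matrices $e_{ij}(a)$ with distinct $i,j\in J$ and $a\in R$. For distinct $i,j,k$ we have $[e_{ij}(a),e_{jk}(b)]=e_{ik}(ab)$. Hence, if $|J|\geqslant 3$, the group $E_J(R)$ is perfect and is the normal closure of any one of its elements $e_{ij}(1)$. In characteristic $0$, the group $E_n(R)$ contains $E_n(\ZZ)=\SL_n(\ZZ)$.

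Let $\Delta_J\leqslant E_J(R)$ be the group of diagonal matrices of determinant $1$ whose entries are $\pm1$ in $J$ and $1$ outside $J$. Put $\Delta=\Delta_{[n]}$.

Fixed point sets need not be manifolds, so we work with homology manifolds over $\ZZ/2$. Our references are \cite{borel,bredon} and the summary in \cite[Section 4]{bv}.

\begin{definition}
A \emph{Smith space} is a locally compact, locally connected, metrisable homology manifold $Z$ of one of two kinds.
\begin{itemize}
\item $Z$ is compact and has the homology of the sphere of the same dimension. We allow dimensions $0$ and $-1$, and set $\delta(Z)=\dim Z+1$.
\item $Z$ is acyclic. We set $\delta(Z)=\dim Z$.
\end{itemize}
\end{definition}

Thus the manifold $X$ in Theorem~\ref{main} is a Smith space with $\delta(X)<2n$.

\begin{fact}[Smith; see {\cite[Section 4]{bv}}]\label{smith}
Let a finite $2$-group $A$ act on a Smith space $Z$. Then $Z^A$ is a Smith space of the same kind. If $\dim Z^A=\dim Z$, then $Z^A=Z$.
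\end{fact}

Let $A$ be a finite elementary abelian $2$-group acting on a Smith space $Z$. The \emph{multiplicity} of a non-trivial character $\chi\colon A\to\{\pm1\}$ is
\[
\mu(\chi)=\dim Z^{\ker\chi}-\dim Z^A.
\]

\begin{fact}[Borel {\cite[Chapter XIII]{borel}}]\label{borel}
We have $\dim Z-\dim Z^A=\sum_{\chi\neq1}\mu(\chi)$.
\end{fact}

In particular, $\sum\mu(\chi)\leqslant\delta(Z)$. For $B\leqslant A$, apply the formula also to $A/B$ acting on $Z^B$ and subtract. This gives
\begin{equation}\label{codim}
\dim Z-\dim Z^B=\sum_{\chi|_B\neq1}\mu(\chi).
\end{equation}
If $A$ is normal in a larger group acting on $Z$, then conjugate characters have equal multiplicities.

An involution $r$ of a Smith space $Z$ is a \emph{reflection} if $Z^r$ has codimension $1$. We call $Z^r$ its \emph{wall}.

\begin{fact}[{\cite[Section 4]{bv}}]\label{sides}
The complement of the wall of a reflection has exactly two components. They are acyclic, and the reflection interchanges them.
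\end{fact}

These components are the \emph{sides} of $r$. The wall has empty interior, so it lies in the closure of each side. A \emph{side function} for $r$ is a map $\eps\colon Z\to\{-1,0,1\}$ which is $0$ on the wall, $1$ on one side and $-1$ on the other. It is constant on every connected set on which it has no zero.

The centraliser of $r$ permutes the two sides. Therefore $\eps$ is preserved by squares and commutators of elements of the centraliser. It is also preserved by any element of the centraliser which has a fixed point off the wall.

The last fact is needed only in Section~\ref{sec:lattices}.

\begin{fact}[Margulis {\cite[Chapter IV]{margulis}}]\label{nst}
Let $n\geqslant3$ and let $\OO$ be an order in a finite-dimensional division algebra over $\QQ$. If\/ $\Gamma$ has finite index in $\SL_n(\OO)$, then every infinite normal subgroup of\/ $\Gamma$ has finite index.
\end{fact}

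\section{Special Cases of Theorem~\ref{main}}\label{sec:special}

Until the end of Section~\ref{sec:ident}, we keep the hypotheses of Theorem~\ref{main}, including the non-triviality of the action. In this section we eliminate all but one of the possibilities for the action of $\Delta$. The first lemma deals with trivial actions of diagonal matrices, in a form that will be used again.

\begin{lemma}\label{modtwo}
Let $|J|=k\geqslant3$, and let $E_J(R)$ act non-trivially on a Smith space $Z$. Assume that $\Delta_J$ acts trivially. Then some subgroup of $E_J(R)$ has as its fixed point set a Smith space of codimension at least $2^{k-1}-1$. In particular, $\delta(Z)\geqslant 2^{k-1}-1$.
\end{lemma}

\begin{proof}
We may take $J=[k]$. Let $A\cong\ZZ^{k-1}$ be generated by the matrices $e_{i1}(1)$, $2\leqslant i\leqslant k$. Each generator is inverted by an element of $\Delta_J$, so $A$ acts through $A/2A$. The group $\SL_{k-1}(\ZZ)$ normalises $A$ and is transitive on the $2^{k-1}-1$ non-trivial characters of $A/2A$. Hence these characters all have the same multiplicity.

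If this multiplicity were $0$, then $A$ would act trivially, and so would its normal closure $E_J(R)$. Thus it is positive, and Fact~\ref{borel} gives the result.
\end{proof}

Let $\chi_i$ be the character of $\Delta$ given by the $i$-th diagonal entry.

\begin{proposition}\label{weights}
For the action of $\Delta$ on $X$, each $\chi_i$ has multiplicity $1$, and every other non-trivial character has multiplicity $0$.
\end{proposition}

\begin{proof}
Since $\delta(X)<2n\leqslant2^{n-1}-1$, Lemma~\ref{modtwo} shows that $\Delta$ acts non-trivially. So some character has positive multiplicity.

The characters of $\Delta$ are the products $\chi_S=\prod_{i\in S}\chi_i$ for $S\subseteq[n]$, where $S$ and its complement give the same character. Signed permutation matrices of determinant $1$ induce all permutations of the indices. Hence $\chi_S$ has $\binom{n}{|S|}$ conjugates, or half that number if $|S|=n/2$. When $2\leqslant|S|\leqslant n-2$, the number of conjugates is at least $2n$, and so $\mu(\chi_S)=0$, with the single possible exception of $n=6$ and $|S|=3$.

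In that case there are ten conjugates, so $\chi=\chi_{\{1,2,3\}}$ has multiplicity at most $1$. Suppose that it is $1$. As $\chi(-I_6)=-1$, the matrix $-I_6$ acts as a reflection on $X^{\ker\chi}$. On the other hand, the matrix
\[
w=\begin{pmatrix}0&-I_3\\ I_3&0\end{pmatrix}\in\SL_6(\ZZ)
\]
normalises $\Delta$ and fixes $\chi=\chi_{\{4,5,6\}}$, so it acts on $X^{\ker\chi}$. Since $w^2=-I_6$, the reflection preserves its own sides. This contradicts Fact~\ref{sides}.

Only the $n$ characters $\chi_i$ remain. Their common multiplicity $\mu$ satisfies $0<n\mu<2n$.
\end{proof}

\medskip
\noindent
{\bf Conclusion.} As far as dimensions of fixed point sets are concerned, $\Delta$ acts on $X$ as it does on one copy of $\RR^n$ plus a trivial summand.

\section{Some Preliminary Results}\label{sec:prelim}

For $I\subseteq[n]$ with $|I|\leqslant n-2$, put
\[
X_I=X^{\Delta_J},\qquad\text{where }J=[n]\setminus I.
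\]
We abbreviate $X_{\{1,2\}}$ to $X_{12}$, and so on. In a linear action, $X_I$ would be the set on which the coordinates indexed by $J$ vanish.

\begin{lemma}\label{dims}
We have $\dim X_I=\dim X_\emptyset+|I|$. If $|J|$ is even, then $X_I$ is invariant under $E_J(R)$.
\end{lemma}

\begin{proof}
The character $\chi_i$ is non-trivial on $\Delta_J$ exactly when $i\in J$, so the first statement follows from \eqref{codim} and Proposition~\ref{weights}. If $|J|$ is even, let $z\in\Delta_J$ have the entry $-1$ at every index of $J$. By \eqref{codim}, $X^z$ has the same dimension as $X_I$, so $X^z=X_I$ by Fact~\ref{smith}. Finally, $z$ is central in $E_J(R)$.
\end{proof}

\begin{lemma}\label{stab}
If $|I|\leqslant2$, then $E_J(R)$ fixes $X_I$ pointwise.
\end{lemma}

\begin{proof}
First let $|J|$ be even and at least $n-1$. Then $E_J(R)$ acts on $X_I$, the group $\Delta_J$ acts trivially there, and
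\[
\delta(X_I)=\delta(X)-|J|\leqslant n<2^{|J|-1}-1.
\]
By Lemma~\ref{modtwo}, $E_J(R)$ fixes $X_I$ pointwise. These groups $E_J(R)$ generate $E_n(R)$, so $E_n(R)$ fixes $X_\emptyset$ pointwise.

Next let $|J|$ be even and $|I|\leqslant3$. Then $|J|\geqslant4$, as $n\geqslant6$. The fixed point set in $X_I$ of any subgroup of $E_J(R)$ contains $X_\emptyset$, whose codimension in $X_I$ is at most $3<2^{|J|-1}-1$. So Lemma~\ref{modtwo} applies again, and $E_J(R)$ fixes $X_I$ pointwise.

Finally let $|J|$ be odd and $|I|\leqslant2$. The groups $E_{J\setminus\{j\}}(R)$, $j\in J$, generate $E_J(R)$. By the previous case, each of them fixes $X_{I\cup\{j\}}\sup\-seteq X_I$ pointwise.
\end{proof}

We now pass to the subspace $Y=X_{1234}$, on which there are reflections. In what follows, $i,j,k,l$ denote the indices $1,2,3,4$ in some order.

Let $r_i\in\Delta$ have the entry $-1$ in positions $i$ and $n$ only. Let $s_{ij}$ be the permutation matrix of the transposition $(i\,j)$ with its $n$-th diagonal entry replaced by $-1$. These matrices and the group $E_{\{1,2,3,4\}}(R)$ centralise $\Delta_{\{5,\dots,n\}}$, so they act on $Y$. By Lemma~\ref{dims}, $r_i$ is a reflection of $Y$ with wall
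\[
W_i=X_{jkl},\qquad\text{and}\qquad W_i\cap W_j=X_{kl}.
\]
Put $\sigma_{ij}=s_{ij}r_ir_j=r_is_{ij}r_i$. On the coordinates $i,j$ this is the map $(x_i,x_j)\mapsto(-x_j,-x_i)$.

\begin{lemma}\label{swap}
The matrices $s_{ij}$ and $\sigma_{ij}$ fix $X_{kl}$ pointwise and act as reflections on $Y$.
\end{lemma}

\begin{proof}
The product $s_{ij}r_i$ lies in $E_{\{i,j\}}(\ZZ)$, so it fixes $X_{kl}$ pointwise by Lemma~\ref{stab}. So do $r_i$ and $r_j$, and the first statement follows.

By \eqref{codim}, the fixed point set of $r_ir_j$ in $Y$ has codimension $2$, so it equals $X_{kl}$. Thus $X_{kl}$ is also the fixed point set in $Y$ of the four-group $\{1,s_{ij},\sigma_{ij},r_ir_j\}$. Since $s_{ij}$ and $\sigma_{ij}$ are conjugate by $r_i$, Fact~\ref{borel} reads
\[
2=2(\dim Y^{s_{ij}}-\dim X_{kl}).
\]
Hence $Y^{s_{ij}}$ and $Y^{\sigma_{ij}}$ have codimension $1$ in $Y$.
\end{proof}

Choose a side function $\eps_3$ for $r_3$ on $Y$. Then $\eps_2=\eps_3\circ s_{23}$ and $\eps_4=\eps_3\circ s_{34}$ are side functions for $r_2$ and $r_4$.

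\begin{lemma}\label{quadrant}
Let $(i,j)$ be $(2,3)$ or $(3,4)$. Then $\sigma_{ij}$ has a side function $\eps$ on $Y$ such that
\[
\eps(q)=\sgn(\eps_i(q)+\eps_j(q))\qquad\text{whenever }\eps_i(q)\eps_j(q)\geqslant0.
\]
\end{lemma}

\begin{proof}
Call $(\eps_i(q),\eps_j(q))$ the type of $q$. The reflection $r_j$ commutes with $r_i$ and has fixed points off $W_i$, so it preserves $\eps_i$. Likewise $r_i$ preserves $\eps_j$. As $s_{ij}$ interchanges $\eps_i$ and $\eps_j$, the map $\sigma_{ij}$ sends points of type $(\alpha,\beta)$ to points of type $(-\beta,-\alpha)$. Hence its wall contains no point of type $(1,1)$, $(1,0)$ or $(0,1)$.

The side $H=\{\eps_i=1\}$ is an acyclic Smith space. The fixed point set of $r_j$ in $H$ is a non-empty open subset of $W_j$, so $r_j$ is a reflection of $H$. Its two sides consist of the points of type $(1,1)$ and of type $(1,-1)$, respectively. Thus the points of type $(1,1)$ form a connected set, and we choose $\eps$ to be $1$ there.

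Points of type $(1,0)$ or $(0,1)$ lie in the closure of this set and off the wall of $\sigma_{ij}$, so $\eps=1$ on them too. Applying $\sigma_{ij}$ gives the formula for the three opposite types. Points of type $(0,0)$ lie in $X_{kl}$, where $\eps=0$ by Lemma~\ref{swap}.
\end{proof}

\section{Additivity}\label{sec:add}

Let $(i,j)$ be $(2,3)$ or $(3,4)$, and let $k<l$ be the other two indices. For a row $\gamma=(a,b)\in R^2$, put
\[
u_i(\gamma)=e_{ik}(a)e_{il}(b),\qquad u_j(\gamma)=e_{jk}(a)e_{jl}(b).
\]
These matrices all commute with each other, and $u_i$ and $u_j$ are additive in $\gamma$.

\begin{lemma}\label{addition}
Let $p\in W_j$ and $\gamma,\gamma'\in R^2$. Put $\alpha=\eps_i(u_i(\gamma)p)$ and $\beta=\eps_j(u_j(\gamma')p)$. If $\alpha\beta\geqslant0$, then
\[
\eps_i(u_i(\gamma+\gamma')p)=\sgn(\alpha+\beta).
\]
\end{lemma}

\begin{proof}
The perfect group $E_{\{j,k,l\}}(R)$ centralises $r_i$, so it preserves $\eps_i$. Likewise $E_{\{i,k,l\}}(R)$ preserves $\eps_j$.

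Let $\eps$ be as in Lemma~\ref{quadrant}, and put $v(\eta)=u_i(\eta)u_j(-\eta)$ for $\eta\in R^2$. The matrices $v(\eta)$ and the group $E_{\{k,l\}}(R)$ centralise $\sigma_{ij}$. For $g\in E_{\{k,l\}}(R)$, regarded as a $2\times2$ matrix, we have $g^{-1}v(\eta)g=v(\eta g)$. The rows $\eta g-\eta$ generate the additive group $R^2$. So every $v(\eta)$ is a product of commutators in the centraliser of $\sigma_{ij}$, and therefore preserves $\eps$.

The point $q=u_i(\gamma)u_j(\gamma')p$ has $\eps_i(q)=\alpha$ and $\eps_j(q)=\beta$. Hence $\eps(q)=\sgn(\alpha+\beta)$. The point
\[
q'=v(\gamma')q=u_i(\gamma+\gamma')p
\]
has $\eps_j(q')=\eps_j(p)=0$. Using Lemma~\ref{quadrant} once more, we get $\eps_i(q')=\eps(q')=\eps(q)$.
\end{proof}

From here on, $u_3$ and $u_4$ refer to the pair $(3,4)$, so that $u_3(a,b)=e_{31}(a)e_{32}(b)$. Put
\[
Z=X_{12}=W_3\cap W_4,\qquad t_x=e_{21}(x)\quad(x\in R).
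\]
The matrices $t_x$ commute with $r_3$ and $r_4$, so they preserve $Z$. For $p\in Z$ define
\[
F_p(\gamma)=\eps_3(u_3(\gamma)p)\quad(\gamma\in R^2),\qquad f_p(a)=F_p(a,0)\quad(a\in R).
\]
Since $s_{34}$ fixes $p$, we also have $F_p(\gamma)=\eps_4(u_4(\gamma)p)$. For fixed $\gamma$, the sets where $F_p(\gamma)=1$ and where $F_p(\gamma)=-1$ are open in $Z$.

The next lemma says that $F_p$ is the sign function of an order on a quotient of the additive group $R^2$, and that its zero set is a saturated left submodule.

\begin{lemma}\label{F}
Let $p\in Z$, $\gamma,\gamma'\in R^2$ and $a,b,x\in R$.
\begin{itemize}
\item[(a)] We have $F_p(-\gamma)=-F_p(\gamma)$. If $F_p(\gamma)F_p(\gamma')\geqslant0$, then
\[
F_p(\gamma+\gamma')=\sgn(F_p(\gamma)+F_p(\gamma')).
\]
\item[(b)] If $F_p(\gamma)=0$, then $u_4(a\gamma)$ fixes $p$, and $F_p(a\gamma)=0$.
\item[(c)] If $b\neq0$ and $F_p(b\gamma)=0$, then $F_p(\gamma)=0$.
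\item[(d)] We have $F_{t_xp}(a,b)=F_p(a+bx,b)$. In particular, $f_{t_xp}=f_p$.
\item[(e)] If $p\in X_1$, then $F_p(a,b)=f_p(a)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The reflection $r_3$ fixes $p$ and inverts $u_3(\gamma)$. This gives the first statement. The second is Lemma~\ref{addition}.

(b) The point $u_3(\gamma)p$ lies in $W_3$ by assumption. It lies in $W_4$ because $u_3(\gamma)$ commutes with $r_4$. Thus both $p$ and $u_3(\gamma)p$ lie in $Z$, and by Lemma~\ref{stab} both are fixed by $e_{43}(a)$. Now
\[
e_{43}(a)\,u_3(\gamma)\,e_{43}(-a)=u_3(\gamma)\,u_4(a\gamma).
\]
Applying both sides to $p$ shows that $u_4(a\gamma)p=p$. Hence $F_p(a\gamma)=\eps_4(p)=0$.

(c) Since $\QQ R$ is a division ring, there is $c\in R$ such that $cb=N$ is a positive integer. By (b), $F_p(N\gamma)=0$. By (a), $F_p(N\gamma)=F_p(\gamma)$.

(d) We have $u_3(a,b)t_x=t_xu_3(a+bx,b)$, and $t_x$ preserves $\eps_3$ because it lies in $E_{\{1,2,4\}}(R)$.

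(e) By Lemma~\ref{stab}, $e_{32}(b)$ fixes $p$.
\end{proof}

By (b) and (c), for each $p\in Z$ either $f_p$ is identically zero, or it vanishes only at $0$. We have to know that the second alternative occurs at a point of $X_1$.

The inverse transpose is an isomorphism $E_n(R^{\rm op})\to E_n(R)$. It sends $e_{ij}(a)$ to $e_{ji}(-a)$ and fixes all signed permutation matrices. Composing with it gives the \emph{dual action} of $E_n(R^{\rm op})$ on $X$. This action also satisfies the hypotheses of Theorem~\ref{main}, and has the same subspaces $X_I$.

\begin{lemma}\label{dual}
For the given action or for its dual, there is a point $o\in X_1$ such that $f_o$ is not identically zero.
\end{lemma}

\begin{proof}
By Lemma~\ref{dims} we can choose $o\in X_1\setminus X_\emptyset$. Suppose that $f_o$ vanishes for both actions. By Lemma~\ref{F}(b), the point $o$ is fixed by $e_{41}(a)$ and by $e_{14}(a)$ for all $a\in R$. It is also fixed by $E_{\{2,\dots,n\}}(R)$, by Lemma~\ref{stab}. These matrices generate $E_n(R)$. Hence $\Delta$ fixes $o$, contrary to $o\notin X_\emptyset$.
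\end{proof}

\section{The Identification of the Ordering}\label{sec:ident}

\noindent
{\bf New Assumption.} An ordering of $D^{\rm op}$ is also an ordering of $D$. So, by Lemma~\ref{dual}, we may fix a point $o\in X_1$ such that $f=f_o$ vanishes only at $0$.

\medskip
By Lemma~\ref{F}(a), $f$ is the sign function of a total order on the additive group of $R$. To bring in multiplication, we move the point $o$ inside $Z$ without changing this order. The set
\[
Z'=\{p\in Z\mid f_p(1)\neq0\}
\]
is open in $Z$. Let $C$ be its connected component containing $o$. Since $Z$ is locally connected, $C$ is open. Being connected, locally connected, locally compact and metrisable, $C$ is path connected. For $a\neq0$, the function $p\mapsto f_p(a)$ has no zero on $C$, so it is constant. Thus
\begin{equation}\label{constant}
f_p=f\qquad\text{for all }p\in C.
\end{equation}

For $p\in Z$ and $x\in R$, put $h_p(x)=\eps_2(t_xp)$.

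\begin{lemma}\label{h}
If $p\in Z\setminus Z'$, then $h_p$ is constant on $R$. If $p\in X_1$, then $h_p=f_p$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{addition} to the pair $(2,3)$ and the rows $(x,0)$ and $(y,0)$. It gives
\[
h_p(x+y)=\sgn(h_p(x)+f_p(y))\qquad\text{whenever }h_p(x)f_p(y)\geqslant0.
\]
Take $x=0$. If $p\notin Z'$, then $f_p(y)=0$, and so $h_p(y)=h_p(0)$. If $p\in X_1$, then $h_p(0)=0$, and so $h_p(y)=f_p(y)$.
\end{proof}

\begin{lemma}\label{reach}
Let $y\in R$ and $f(y)=1$. Then there is a point $p_1\in C$ such that
\[
F_{p_1}(a,b)=f(a+by)\qquad\text{for all }a,b\in R.
\]
\end{lemma}

\begin{proof}
We first show that $h_p(-y)=0$ for some $p\in C$. Suppose not. Then $h_p(-y)$ is constant on $C$. By Lemma~\ref{h}, its value is $h_o(-y)=f(-y)=-1$.

The matrix $r_2$ acts on $Z$ as a reflection with wall $X_1$. Hence
\[
Q=\{p\in Z\mid\eps_2(p)=1\}
\]
is one of its sides. So $Q$ is connected, and $o$ lies in its closure. As $C$ is open, $Q$ meets $C$.

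Let $p$ be a point of the boundary of $C$ in $Z$. Then $h_p(-y)\leqslant0$. Also $p\notin Z'$, so $h_p$ is constant by Lemma~\ref{h}. Therefore $\eps_2(p)=h_p(0)\leqslant0$, that is, $p\notin Q$. Thus $Q$ does not meet the boundary of $C$, and $Q\subseteq C$.

However, $t_yo\in Q$, because $\eps_2(t_yo)=h_o(y)=f(y)=1$. At this point $h_{t_yo}(-y)=\eps_2(o)=0$, a contradiction.

So choose $p_1\in C$ with $h_{p_1}(-y)=0$. Then $q=t_{-y}p_1$ lies in $Z\cap W_2=X_1$. By Lemma~\ref{F}(d) and \eqref{constant}, $f_q=f_{p_1}=f$. By Lemma~\ref{F}(d) and (e),
\[
F_{p_1}(a,b)=F_q(a+by,b)=f(a+by).\qedhere
\]
\end{proof}

\begin{proposition}\label{mult}
Let $b,x,y\in R$ and $f(x)=f(y)=1$. Then $f(bx)=f(by)$.
\end{proposition}

\begin{proof}
We may assume $b\neq0$. Take $p_1$ as in Lemma~\ref{reach}, and a path in $C$ from $o$ to $p_1$. The function $p\mapsto F_p(0,1)$ is $0$ at $o$, by Lemma~\ref{F}(e), and it is $f(y)=1$ at $p_1$. Let $p_0$ be its last zero along the path, and let $L$ be the part of the path from $p_0$ to $p_1$. Then $F_p(0,1)\geqslant0$ on $L$.

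By \eqref{constant}, $F_p(x,0)=1$ on $L$. Hence $F_p(x,1)=1$ on $L$, by Lemma~\ref{F}(a). By Lemma~\ref{F}(c), the function $p\mapsto F_p(bx,b)$ has no zero on $L$. It is therefore constant on $L$.

At $p_0$ we have $F_{p_0}(0,b)=0$ by Lemma~\ref{F}(b), and so
\[
F_{p_0}(bx,b)=F_{p_0}(bx,0)=f(bx).
\]
At $p_1$ we have $F_{p_1}(bx,b)=f(bx+by)$. Thus $f(bx)=f(bx+by)$. Interchanging $x$ and $y$ gives $f(by)=f(bx+by)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $e=f(1)\in\{\pm1\}$, so that $f(e)=1$. If $f(x)=1$, then Proposition~\ref{mult} gives $f(bx)=f(be)=ef(b)$. Since $f$ is odd, it follows that
\[
f(bx)=e\,f(b)f(x)\qquad\text{for all }b,x\in R.
\]
Hence $ef$ is multiplicative. Together with Lemma~\ref{F}(a), this shows that $P_0=\{a\in R\mid ef(a)=1\}$ is closed under addition and multiplication, and that $R=P_0\sqcup\{0\}\sqcup(-P_0)$. As $D=\QQ R$, the positive rational multiples of the elements of $P_0$ form an ordering of $D$.
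\end{proof}

\section{Lattices}\label{sec:lattices}

It remains to deduce Corollary~\ref{integers} and Theorem~\ref{lattices}. We use the following standard observation.

\begin{lemma}\label{arch}
An ordered division algebra $D$ of finite dimension over $\QQ$ embeds in $\RR$.
\end{lemma}

\begin{proof}
Every $a\in D$ is a root of a monic polynomial over $\QQ$. So $|a|$ is at most $1$ plus the sum of the absolute values of the coefficients. The order is therefore Archimedean, and $a\mapsto\sup\{c\in\QQ\mid c<a\}$ is a ring embedding of $D$ in $\RR$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{integers}]
By \cite{bms}, $\SL_n(\OO)=E_n(\OO)$. A totally imaginary field does not embed in $\RR$, so Theorem~\ref{main} and Lemma~\ref{arch} apply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattices}]
Since $\Gamma$ has finite index in $\SL_n(\OO)$, there is an integer $m\geqslant1$ such that $\Gamma$ contains $e_{ij}(ma)$ for all $i\neq j$ and $a\in\OO$. It also contains $\SL_n(\ZZ)$. Hence it contains $E_n(R)$, where $R$ is the subring $\ZZ+m\OO$. We have $\QQ R=D$, and $D$ cannot be ordered, by Lemma~\ref{arch}. So in the stated dimensions $E_n(R)$ acts trivially, by Theorem~\ref{main}. The kernel of the action of $\Gamma$ is then infinite, and it has finite index by Fact~\ref{nst}.

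If $D$ embeds in $M_2(\RR)$, then $\Gamma$ acts linearly on $\RR^{2n}$, and hence on the sphere $S^{2n-1}$ of rays. In both actions $e_{12}(1)$ has infinite order.
\end{proof}

If $D$ does embed in $\RR$, then $\Gamma$ acts with infinite image on $S^{n-1}$ and on $\RR^n$. These dimensions are minimal, by Facts~\ref{old} and~\ref{nst} applied to $E_n(R)$ as above. Table~\ref{table} collects the resulting values.

\begin{table}[!ht]
\begin{center}
\begin{tabular}{lcc}
$D$ & Sphere & Acyclic manifold\\
\hline
number field with a real place & $n-1$ & $n$\\
totally imaginary number field & $2n-1$ & $2n$\\
indefinite quaternion algebra over $\QQ$ & $2n-1$ & $2n$
\end{tabular}
\end{center}
\caption{The least dimension in which $\SL_n(\OO)$, $n\geqslant6$, acts by homeomorphisms with infinite image.}
\label{table}
\end{table}

\begin{thebibliography}{99}

\bibitem{abz} J. An, A. Brown and Z. Zhang, \emph{Zimmer's conjecture for non-split semisimple Lie groups}, preprint, 2024.

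\bibitem{bms} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for ${\rm SL}_n$ $(n\geq3)$ and ${\rm Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem{bb} A. Berkman and A. Borovik, \emph{Groups of finite Morley rank with a pseudoreflection action}, J. Algebra 368 (2012), 237--250.

\bibitem{borel} A. Borel, \emph{Seminar on Transformation Groups}, Annals of Mathematics Studies 46, Princeton University Press, 1960.

\bibitem{bredon} G. E. Bredon, \emph{Sheaf Theory}, second edition, Springer, 1997.

\bibitem{bv} M. R. Bridson and K. Vogtmann, \emph{Actions of automorphism groups of free groups on homology spheres and acyclic manifolds}, Comment. Math. Helv. 86 (2011), 73--90.

\bibitem{bfh} A. Brown, D. Fisher and S. Hurtado, \emph{Zimmer's conjecture for non-uniform lattices: escape of mass and growth of cocycles}, arXiv:2105.14541.

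\bibitem{brhw} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Boundary actions by higher-rank lattices: classification and embedding in low dimensions, local rigidity, smooth factors}, arXiv:2405.16202.

\bibitem{dh} B. Deroin and S. Hurtado, \emph{Non left-orderability of lattices in higher rank semi-simple Lie groups}, preprint, 2020.

\bibitem{fisher} D. Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, in: Geometry, Rigidity, and Group Actions, University of Chicago Press, 2011; arXiv:0809.4849.

\bibitem{margulis} G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{parwani} K. Parwani, \emph{Actions of ${\rm SL}(n,\ZZ)$ on homology spheres}, Geom. Dedicata 112 (2005), 215--223.

\bibitem{sperner} E. Sperner, \emph{Die Ordnungsfunktionen einer Geometrie}, Math. Ann. 121 (1949), 107--130.

\bibitem{weinberger} S. Weinberger, \emph{Some remarks inspired by the $C^0$ Zimmer program}, in: Geometry, Rigidity, and Group Actions, University of Chicago Press, 2011.

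\bibitem{witte} D. Witte, \emph{Arithmetic groups of higher $\QQ$-rank cannot act on $1$-manifolds}, Proc. Amer. Math. Soc. 122 (1994), 333--340.

\bibitem{ye} S. Ye, \emph{Low-dimensional representations of matrix groups and group actions on CAT(0) spaces and manifolds}, J. Algebra 409 (2014), 219--243.

\bibitem{yesurvey} S. Ye, \emph{A survey of topological Zimmer's program}, arXiv:2002.01206.

\bibitem{zimmermann} B. Zimmermann, \emph{${\rm SL}(n,\ZZ)$ cannot act on small spheres}, Topology Appl. 156 (2009), 1167--1169.

\end{thebibliography}

\end{document}
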